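\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Area}{\mathrm{Area}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}

\title[Minimal Hypersurfaces of Every Index and Large Area]{Minimal Hypersurfaces of Every Morse Index and Large Area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M^{n+1},g)$, $3\le n+1\le 7$, be a closed manifold with a bumpy metric. We prove that every positive integer $p$ is the Morse index of a connected closed embedded two-sided minimal hypersurface. If $M$ contains a connected two-sided stable minimal hypersurface $S$, these can be chosen with area $ap+b+o(1)$, where $a\ge \Area(S)$. If $M$ contains infinitely many such $S$, then every index is attained with arbitrarily large area. This sharpens a theorem of Y. Li \cite{Li} and extends results of Marques and Neves \cite{MN26} from index one to every index.
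\end{abstract}
\maketitle

\section{Introduction}

A closed Riemannian manifold $(M^{n+1},g)$ with $3\le n+1\le 7$ contains a closed embedded minimal hypersurface, by the work of Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS}. A. Song \cite{Song}, building on Marques--Neves \cite{MN17}, proved that it contains infinitely many. The next problem is to decide which areas and Morse indices occur.

We study this problem for \emph{bumpy} metrics, those for which no closed immersed minimal hypersurface carries a nonzero Jacobi field. They are generic by a theorem of B. White \cite{W17}. For such metrics, X. Zhou's multiplicity one theorem and the index theorem of Marques--Neves describe the hypersurfaces that realize the volume spectrum $\{\omega_p(M,g)\}$.

\begin{theorem}[\cite{Zhou,MN21}]\label{thm:closed}
If $g$ is bumpy and $3\le n+1\le7$, then for each $p\ge1$ there is a disjoint union of closed embedded two-sided minimal hypersurfaces with total area $\omega_p(M,g)$ and total index $p$.
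\end{theorem}

By the Weyl law \cite{LMN}, $\omega_p(M,g)$ is asymptotic to a positive multiple of $p^{1/(n+1)}$. The theorem does not say how area and index are shared among the components. To discuss connected hypersurfaces, let $\cM_p$ be the set of connected closed embedded two-sided minimal hypersurfaces of index exactly $p$, so that $\cM_0$ consists of the stable ones. Put
\[
\cN_p(L)=\#\{\Gamma\in\cM_p:\ \Area(\Gamma)\le L\}.
\]
For a bumpy metric this number is finite, by Sharp's compactness theorem \cite{Sharp}.

Chodosh and Mantoulidis \cite{CM} found connected minimal hypersurfaces of unbounded area in every bumpy manifold. Y. Li then made the area and the index large at the same time.

\begin{theorem}[{\cite[Theorems 3 and 4]{Li}}]\label{thm:Li}
If $g$ is bumpy and $3\le n+1\le7$, there is a sequence in $\bigcup_p\cM_p$ along which both area and index tend to infinity. If, in addition, $M$ has only finitely many stable minimal hypersurfaces, there are $\Gamma_p\in\cM_p$, $p\ge1$, whose areas are asymptotic to a positive multiple of either $p^{1/(n+1)}$ or $p$.
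\end{theorem}

Li--Wang \cite{LW} extended the first assertion to generic metrics in dimension eight. Stevens--Sun \cite{StS} obtained unbounded area for many non-bumpy metrics, including the analytic ones. For a generic metric and any $S\in\cM_0$, Song--Zhou \cite{SZ} constructed a sequence that concentrates along $S$ and whose ratio of area to index tends to $\Area(S)$. Their theorem does not prescribe the indices in the sequence.

A prescribed index was recently treated by Marques--Neves \cite[Proposition 3.4 and Theorem 1.5]{MN26}. For a bumpy metric, they showed that each $S\in\cM_0$ is disjoint from a member of $\cM_1$ of larger area, and that $\cM_1$ is infinite when the cup product on $H^1(M)$ is nontrivial. This suggests the following question.

\medskip
\noindent\textbf{Q}: \textit{In a bumpy manifold, can the index of a connected minimal hypersurface be prescribed arbitrarily, and how large can its area then be made?}
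\medskip

We show that every positive index occurs, and that the area can be made at least $p$ times that of any member of $\cM_0$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $(M^{n+1},g)$, $3\le n+1\le7$, be a closed connected manifold with a bumpy metric. Then $\cM_p\neq\emptyset$ for every $p\ge1$. More precisely:
\begin{enumerate}
\item If $\cM_0=\emptyset$, there are $\Gamma_p\in\cM_p$, $p\ge1$, with $\Area(\Gamma_p)=\omega_p(M,g)$.
\item For every $S\in\cM_0$ there are $\Sigma\in\cM_0$ with $\Area(\Sigma)\ge\Area(S)$, and $\Gamma_p\in\cM_p$, $p\ge1$, disjoint from $S$, such that
\[
\Area(\Gamma_p)-p\,\Area(\Sigma)
\]
is nonnegative, nondecreasing in $p$, and bounded.
\item There is $\Lambda=\Lambda(M,g)$ such that for every $p\ge1$ there is an at most $\Lambda$-to-one map $\cM_0\to\cM_p$, $S\mapsto\Gamma(S)$, with
\[
p\,\Area(S)\le\Area(\Gamma(S))\le(\Lambda p)^{\Lambda}\Area(S).
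\]
In particular, $\cN_p\big((\Lambda p)^\Lambda L\big)\ge\Lambda^{-1}\cN_0(L)$ for all $L>0$.
\end{enumerate}
\end{theorem}

Part (1) is already in \cite{Li}. Part (2) removes the finiteness hypothesis from Theorem \ref{thm:Li}. It also replaces the error term $O(p^{1/(n+1)})$ of \cite{Song,Li} by a convergent one. Part (3) shows that area and index can often be chosen independently.

\begin{corollary}\label{cor}
Let $(M,g)$ be as in Theorem \ref{thm:main}. If $\cM_0$ is infinite, then every $\cM_p$ contains hypersurfaces of arbitrarily large area. This holds whenever $M$ is orientable and the cup product $H^1(M;\mathbb R)\times H^1(M;\mathbb R)\to H^2(M;\mathbb R)$ is nonzero. If $M$ is the torus $T^{n+1}$, then
\[
\liminf_{L\to\infty}L^{-(n+1)}\cN_p(L)>0\qquad\text{for every }p\ge0.
\]
\end{corollary}

\begin{remark}
Some hypothesis on $g$ is needed in part (2). In a flat torus, a connected closed minimal hypersurface disjoint from a flat subtorus of codimension one is a parallel subtorus, by the maximum principle. We do not decide here whether the first assertion of Theorem \ref{thm:Li} holds for all metrics. Nor do we bound the areas of all members of $\cM_p$ from above, or claim that the factor $(\Lambda p)^\Lambda$ is optimal.
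\end{remark}

The proof in \cite{Li} cuts $M$ repeatedly along stable hypersurfaces, and it loses control of the exact index when the cutting never ends. We prove that the cutting always ends. Given a finite family $\cF$ of pairwise disjoint members of $\cM_0$, call the metric completion of a component of $M\setminus\bigcup\cF$ a \emph{piece} of $\cF$.

\begin{theorem}\label{thm:finite}
Let $(M^{n+1},g)$, $3\le n+1\le7$, be closed and connected, with any smooth metric. There is $K=K(M,g)$ such that, for every finite family $\cF$ of pairwise disjoint members of $\cM_0$:
\begin{enumerate}
\item each piece of $\cF$ has at most $K$ boundary components;
\item if $S_1,\dots,S_k\in\cF$ and $\Area(S_{i+1})>2\Area(S_i)$ for all $i<k$, then $k\le K$.
\end{enumerate}
Consequently, every family of pairwise disjoint members of $\cM_0$ has bounded area, and is finite if $g$ is bumpy.
\end{theorem}

This is a geometric form of the Kneser--Haken finiteness theorem of three-manifold topology (see \cite{Hempel}), and we borrow its idea that all but boundedly many pieces are interval bundles. Curvature estimates without area bounds take the place of normal surface theory. In dimension seven these estimates rest on the recent preprint of Hong--Li--Wang \cite{HLW}.

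Theorem \ref{thm:finite} is proved in Section 2. In Section 3 we sharpen the estimate for Song's cylindrical widths, and prove an intersection lemma which shows both that the min-max hypersurface is connected and that it determines its piece. Section 4 combines these results.

\medskip
\noindent\textbf{Notation:} Hypersurfaces are smooth, closed and embedded unless we say otherwise. For a piece $N$, we identify its interior $N^\circ$ with an open subset of $M$. Each component of $\partial N$ is a copy of a member of $\cF$, and one member may occur twice. We write $a(N)$ for the largest area of a component of $\partial N$. The only piece of the empty family is $M$.

\section{Finiteness for Disjoint Stable Minimal Hypersurfaces}

Bumpiness is not assumed in this section.

\subsection{Thin Pieces}

The stable Bernstein theorem states that a complete connected two-sided stable minimal immersed hypersurface in $\mathbb R^{n+1}$, $2\le n\le6$, is a hyperplane. It is proved in \cite{dCP,FCS,Pog} for $n=2$, and in \cite{CL}, \cite{CLMS}, \cite{Mazet} and \cite{HLW} for $n=3,4,5$ and $6$ respectively. It implies that the second fundamental forms satisfy
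\begin{equation}\label{eq:curv}
|A_S|\le C_0(M,g)\qquad\text{for all }S\in\cM_0.
\end{equation}
Otherwise, rescaling a sequence at points of maximal curvature would produce a complete two-sided stable minimal immersion in $\mathbb R^{n+1}$ with $|A|=1$ at some point.

\begin{lemma}\label{lem:thin}
There is $\delta=\delta(M,g)>0$ with the following property. Let $N$ be a piece of a nonempty family $\cF$, and suppose that $N^\circ$ contains no geodesic ball of radius $\delta$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\partial N$ has exactly two components, and their areas differ by a factor of at most $2$.
\item[(b)] $\partial N$ is connected, and $N^\circ$ contains a hypersurface $P$ which meets some loop in $N$ transversally and exactly once.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F=\bigcup\cF$. Below, $o(1)$ tends to zero with $\delta$ at a rate depending only on $(M,g)$.

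By \eqref{eq:curv}, each point of $F$ has a neighborhood in $F$ which is a graph, with uniformly bounded $C^2$ norm, over a tangent disc of fixed radius. If two points of $F$ are within $100\delta$ of each other, their tangent spaces make an angle $o(1)$. Indeed, the two graphs would otherwise cross, whereas $F$ is embedded.

Fix $x\in\partial N$ and take normal coordinates $(y,t)\in\mathbb R^n\times\mathbb R$ at $x$, with $\partial_t$ the inner normal of $N$ at $x$. The part of $F$ in $\{|y|<20\delta,\ |t|<20\delta\}$ is then covered by finitely many disjoint graphs $t=u_i(y)$ over $\{|y|<20\delta\}$, each contained in $F$ and with $|\nabla u_i|=o(1)$. Let $u_0$ be the one through $x$.

Some graph satisfies $0<u_i(0)<4\delta$, since otherwise the ball of radius $\delta$ about $(0,2\delta)$ would lie in $N^\circ$. Let $u_1$ be the lowest such graph. The slab $\{u_0\le t\le u_1\}$ is an open subset of $N$. The inner normal geodesic from $x$ crosses this slab and first returns to $\partial N$ at a point $\tau(x)$ on the graph of $u_1$. It has length less than $4\delta$ and arrives at an angle $\pi/2+o(1)$.

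By transversality, $\tau:\partial N\to\partial N$ is smooth. By \eqref{eq:curv} and these bounds on length and angle, $d\tau$ changes lengths by a factor $1+o(1)$. So $\tau$ is a local diffeomorphism, and it maps each component $\Sigma$ of $\partial N$ onto a component $\Sigma'$. Since $\tau(\tau(x))$ lies on the graph of $u_0$, we also have $\tau(\Sigma')=\Sigma$. For small $\delta$, the areas of $\Sigma$ and $\Sigma'$ therefore differ by a factor of at most $2$.

Let $W\subset N$ be the union of the normal segments from $x$ to $\tau(x)$, for $x\in\Sigma\cup\Sigma'$. It is compact. It is also open in $N$: a point near the segment at $x$ lies in the slab, and hence on the normal segment from its nearest point on the graph of $u_0$. Thus $W=N$ and $\partial N=\Sigma\cup\Sigma'$. If $\Sigma\ne\Sigma'$, this is (a).

Suppose that $\Sigma=\Sigma'$. Near each normal segment, let $d_0$ and $d_1$ be the distances to the two graphs bounding the slab. The unordered pair $\{d_0,d_1\}$ does not depend on the coordinates, and $\nabla d_0=-\nabla d_1+o(1)$. Hence $P=\{d_0=d_1\}$ is a hypersurface in $N^\circ$, and each normal segment crosses it transversally exactly once. Closing up one segment by a path in $\Sigma$ gives (b).
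\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}

Let $v\ge1$ bound the number of disjoint balls of radius $\delta$ in $M$, and put
\[
\beta=\dim H_1(M;\mathbb Z_2),\qquad K=2v+4\beta.
\]
We may assume $\cF\ne\emptyset$. Call a piece \emph{parallel} if it satisfies (a).

A piece that is not parallel either contains a ball of radius $\delta$ or satisfies (b). At most $v$ pieces contain such a ball. At most $\beta$ pieces satisfy (b): the loop of each has mod $2$ intersection number one with its own $P$ and zero with the others, so the loops are independent in $H_1(M;\mathbb Z_2)$.

Form the graph $G$ whose vertices are the pieces and whose edges are the members of $\cF$, each joining the pieces on its two sides. It is connected, and $\deg N$ is the number of components of $\partial N$. Collapsing the complement of thin collars of the members of $\cF$ gives a map $M\to G$ that is surjective on fundamental groups. Hence $b_1(G)\le\beta$, and
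\[
\sum_N(\deg N-2)=2b_1(G)-2\le2\beta.
\]
Parallel pieces contribute zero to this sum, so
\begin{equation}\label{eq:deg}
\sum_{N\text{ not parallel}}\deg N\le2\beta+2(v+\beta)=K.
\end{equation}
Since $K\ge2$, this proves (1).

For (2) we may take $\cF=\{S_1,\dots,S_k\}$ with $k\ge2$. The hypothesis on the areas rules out a parallel piece bounded by two different members. A parallel piece bounded twice by one member would make $G$ a single loop, which is impossible as $k\ge2$. So no piece is parallel, and \eqref{eq:deg} gives $2k\le K$.

A disjoint family with unbounded area would violate (2). For a bumpy metric, a family with bounded area is finite, because $\cN_0(L)<\infty$. \qed

\section{Area and Connectedness of Confined Min-max Hypersurfaces}

From now on $(M,g)$ is as in Theorem \ref{thm:main}. By the monotonicity formula, there is $\alpha>0$ such that every minimal hypersurface in $M$ has area at least $\alpha$.

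\subsection{Widths of a Piece with Cylindrical Ends}

Let $N$ be a piece with nonempty boundary. Attach product cylinders to obtain
\[
N_L=N\cup(\partial N\times[0,L]),\qquad \cC(N)=N\cup(\partial N\times[0,\infty)).
\]
A \emph{$p$-sweepout} of $N_L$ is a flat-continuous map $\Phi$ from a finite complex to the space of relative mod $2$ cycles of $(N_L,\partial N_L)$, with no concentration of mass, such that $(\Phi^*\lambda)^p\ne0$. Here $\lambda$ is the degree one class that detects the loops $\partial\Omega_s$ in which $\Omega_1$ is the complement of $\Omega_0$. The width $\omega_p(N_L)$ is the infimum over $p$-sweepouts of the supremum of the mass \cite{LMN}. Following \cite{Song}, put $\omega_p(\cC(N))=\lim_{L\to\infty}\omega_p(N_L)$.

We use two known results. The first is part of Song's cylindrical Weyl law \cite{Song}, and the second is Li's confined min-max theorem \cite[Theorem 5]{Li}.

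\begin{theorem}[Song, Li]\label{thm:conf}
For every $p\ge1$ the following hold.
\begin{enumerate}
\item $\omega_p(\cC(N))\ge p\,a(N)$ and $\omega_{p+1}(\cC(N))\ge\omega_p(\cC(N))+a(N)$.
\item $N^\circ$ contains a disjoint union of connected two-sided minimal hypersurfaces with total area $\omega_p(\cC(N))$ and total index $p$.
\end{enumerate}
\end{theorem}

Song also proved that $\omega_p(\cC(N))\le p\,a(N)+O(p^{1/(n+1)})$. We show that the error is bounded. As in \cite{MN17,Song}, we use level sets at the roots of polynomials. The gain comes from sharing a total degree $p$ among all parts of the manifold.

\begin{lemma}\label{lem:width}
There is $C_1=C_1(M,g)$ such that, for every piece $N$ with nonempty boundary and every $p\ge1$,
\[
\omega_p(\cC(N))\le p\,a(N)+\Area(\partial N)+C_1.
\]
\end{lemma}

\begin{proof}
Fix a smooth triangulation of $M$ and a nonconstant affine function on each top-dimensional simplex. If the triangulation is fine enough, all level sets of these functions have area at most $\alpha$. Let $C_1$ be the area of the $n$-skeleton.

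Up to a null set, $N_L$ is a disjoint union of sets $R_1,\dots,R_r$. These are the intersections of $N^\circ$ with the open top-dimensional simplices, together with the cylinders $\Sigma\times(0,L)$ over the components $\Sigma$ of $\partial N$. Let $f_j:R_j\to\mathbb R$ be the affine function in the first case and the height in the second. Every level set of every $f_j$ has area at most $a(N)$.

Regard $S^p$ as the unit sphere in the space of real polynomials of degree at most $p$. It has a cell structure whose two $k$-cells consist of the polynomials of degree exactly $k$ with positive, respectively negative, leading coefficient. Then
\[
X=\Big\{Q=(Q_1,\dots,Q_r)\in(S^p)^r:\ \sum_j\deg Q_j\le p\Big\}
\]
is the $p$-skeleton of $(S^p)^r$, so it is $(p-1)$-connected. Extending over one hemisphere at a time, we obtain a continuous map $\psi:S^p\to X$ with $\psi(-z)=-\psi(z)$.

For $Q\in X$ put
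\[
\Omega(Q)=\bigcup_{j=1}^r\{x\in R_j:\ Q_j(f_j(x))>0\}.
\]
The zero set of each $Q_j\circ f_j$ has zero volume. Hence $\Omega(Q)$ depends continuously on $Q$ in $L^1$, and $\Omega(-Q)$ is the complement of $\Omega(Q)$ up to a null set. The relative boundaries $\partial\Omega(\psi(z))$ therefore define a flat-continuous map $\Phi$ on $\mathbb{RP}^p$. A path from $z$ to $-z$ joins a set to its complement, so $\Phi^*\lambda$ generates $H^1(\mathbb{RP}^p;\mathbb Z_2)$ and $(\Phi^*\lambda)^p\ne0$.

Each cycle in the image of $\Phi$ is contained in the union of the $n$-skeleton, $\partial N$, and at most $\sum_j\deg Q_j\le p$ level sets. Its mass is thus at most $C_1+\Area(\partial N)+p\,a(N)$. For the same reason its mass in any ball of radius $\rho$ is $O(\rho^n)$, uniformly in $z$, so mass does not concentrate. Thus $\Phi$ is a $p$-sweepout of $N_L$, and its mass bound is independent of $L$.
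\end{proof}

By Theorem \ref{thm:finite}(1), $\Area(\partial N)\le K a(N)$. With $B=1+K+C_1/\alpha$ we get
\begin{equation}\label{eq:B}
\omega_p(\cC(N))\le B\,p\,a(N).
\end{equation}

\subsection{An Intersection Property}

We recall White's description of the long-time behavior of mean convex sets \cite[Sections 3 and 11]{W00}. Let $E\subset M$ be a compact domain with smooth boundary whose mean curvature vector points strictly inward. Its level set flow $E_t$ is decreasing, and the area of $\partial E_t$ is nonincreasing. Put $E_\infty=\bigcap_tE_t$. Since $n+1\le7$, the set $\partial E_\infty$ is a finite, possibly empty, disjoint union of smooth stable minimal hypersurfaces, and $\partial E_t$ converges to it smoothly with one or two sheets. In particular each of these hypersurfaces has area at most $\Area(\partial E)$. By the avoidance principle, every minimal hypersurface in the interior of $E$ is contained in $E_\infty$.

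The next lemma is a variant of the Frankel property used in \cite{Song,Li}. Its hypothesis involves only stable hypersurfaces of bounded area, and its conclusion allows the second hypersurface to leave the piece.

\begin{lemma}\label{lem:meet}
Let $N$ be a piece, possibly $M$, and let $\Gamma\subset N^\circ$ be a connected two-sided minimal hypersurface. Suppose that $N^\circ$ contains no member of $\cM_0$ of area at most $2\Area(\Gamma)$. Then every connected two-sided minimal hypersurface $\Gamma'\subset M$ that meets $N^\circ$ also meets $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma'\cap\Gamma=\emptyset$. By hypothesis $\Gamma$ is unstable. Let $\phi>0$ be the first eigenfunction of its Jacobi operator, and let $O$ be the open region between the normal graphs of $\pm\varepsilon\phi$. For small $\varepsilon$, the closure of $O$ misses $\Gamma'$ and $\partial N$, the domain $E=M\setminus O$ is strictly mean convex, and $\Area(\partial E)\le2\Area(\Gamma)$. Then $E_\infty$ contains $\Gamma'$ and the image of $\partial N$.

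Let $U$ be the component of $M\setminus E_\infty$ containing $\Gamma$. Then $U\subset N^\circ$, and $\partial U$ is a union of components of $\partial E_\infty$. The set $U$ fills at least one side of such a component $T$ near each point of $T$. So the strong maximum principle gives:
\begin{equation}\label{eq:max}
\text{a connected minimal hypersurface in $E_\infty$ that meets $T$ equals $T$.}
\end{equation}

Let $T_1,\dots,T_k$ be the components of $\partial U$ that meet $N^\circ$. By \eqref{eq:max} they miss $\partial N$, so they lie in $N^\circ$. They are stable and have area at most $2\Area(\Gamma)$, so by hypothesis they are one-sided. Removing disjoint one-sided hypersurfaces does not disconnect a manifold. As $U$ is open and closed in $N^\circ\setminus\bigcup_iT_i$, it follows that
\[
U=N^\circ\setminus\bigcup_iT_i.
\]
Now $\Gamma'$ meets $N^\circ$ but not $U$, so it meets some $T_i$. By \eqref{eq:max} we get $\Gamma'=T_i$, which is impossible because $\Gamma'$ is two-sided.
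\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\noindent\textbf{Part (1).} If $\cM_0=\emptyset$, Lemma \ref{lem:meet} with $N=M$ shows that the hypersurface of Theorem \ref{thm:closed} has only one component.

\medskip
\noindent\textbf{Part (2).} Start with $\{S\}$ and keep adding members of $\cM_0$ disjoint from those already chosen. By Theorem \ref{thm:finite}, this ends in a finite maximal family $\cF$. Let $N$ be a piece of $\cF$ adjacent to $S$, and let $\Sigma$ be a boundary component of largest area. Then $\Area(\Sigma)=a(N)\ge\Area(S)$.

By maximality, $N^\circ$ contains no member of $\cM_0$. Lemma \ref{lem:meet} therefore shows that, for every $p$, the union in Theorem \ref{thm:conf}(2) has a single component $\Gamma_p$. It lies in $\cM_p$, misses $S$, and has area $\omega_p(\cC(N))$. The sequence $\Area(\Gamma_p)-p\,\Area(\Sigma)$ is nonnegative and nondecreasing by Theorem \ref{thm:conf}(1), and bounded by Lemma \ref{lem:width}.

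\medskip
\noindent\textbf{Part (3).} In part (2) we have no upper bound for $\Area(\Sigma)$ in terms of $\Area(S)$. So we now cut only along hypersurfaces that are small enough to affect the $p$-th width. Fix $p\ge1$.

\smallskip
\noindent\textit{Step 1: choice of a piece.} Given $S\in\cM_0$, choose one of its sides. We define families $\{S\}=\cF_0\subset\cF_1\subset\cdots$. Let $N_j$ be the piece of $\cF_j$ on the chosen side of $S$, and put $a_j=a(N_j)$. To obtain $\cF_{j+1}$, add to $\cF_j$ a maximal family of pairwise disjoint members of $\cM_0$ that lie in $N_j^\circ$ and have area at most $4Bp\,a_j$. Then
\[
a_0=\Area(S),\qquad \Area(S)\le a_{j+1}\le4Bp\,a_j,
\]
and $N_{j+1}^\circ$ contains no member of $\cM_0$ of area at most $4Bp\,a_j$.

The numbers $a_0,\dots,a_j$ are areas of members of $\cF_j$. By Theorem \ref{thm:finite}(2), there is thus some $j\le K-1$ with $a_{j+1}\le2a_j$. Put $N(S)=N_{j+1}$. By \eqref{eq:B},
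\begin{equation}\label{eq:stop}
2\,\omega_p(\cC(N(S)))\le4Bp\,a_j\le(4Bp)^K\Area(S).
\end{equation}

\smallskip
\noindent\textit{Step 2: the hypersurface.} Apply Theorem \ref{thm:conf}(2) to $N(S)$. By the first inequality in \eqref{eq:stop}, each resulting component satisfies the hypothesis of Lemma \ref{lem:meet}. Hence there is only one, which we call $\Gamma(S)$. It lies in $\cM_p$, and Theorem \ref{thm:conf}(1) and \eqref{eq:stop} give
\[
p\,\Area(S)\le\Area(\Gamma(S))\le(4Bp)^K\Area(S).
\]

\smallskip
\noindent\textit{Step 3: the hypersurface determines the piece.} Suppose that $\Gamma(S)=\Gamma(S')=\Gamma$. The boundary components of $N(S')$ are two-sided minimal hypersurfaces disjoint from $\Gamma$. By Lemma \ref{lem:meet} applied in $N(S)$, none of them meets $N(S)^\circ$. Since $N(S)^\circ$ is connected and contains $\Gamma$, we get $N(S)^\circ\subset N(S')^\circ$. By symmetry the two sets are equal.

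In particular $S'$ is one of the boundary hypersurfaces of $N(S)$, of which there are at most $K$. This proves part (3) with $\Lambda=\max\{4B,K\}$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
If $\cM_0$ is infinite, its areas are unbounded because $\cN_0(L)<\infty$. The first assertion then follows from Theorem \ref{thm:main}(3).

Let $M$ be orientable. Since $n+1\le7$, every nonzero $h\in H_n(M;\mathbb Z)$ has an area-minimizing representative $\sum_im_iS_i$, where the $m_i$ are positive integers and the $S_i$ are pairwise disjoint oriented members of $\cM_0$. The Poincar\'e duals of the $S_i$ span a subspace of $H^1(M;\mathbb R)$ that contains the dual of $h$ and on which the cup product vanishes. If $\cM_0$ were finite, finitely many such subspaces would cover the integer lattice. One of them would then be all of $H^1(M;\mathbb R)$, and the cup product would be zero. This proves the second assertion.

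Finally, let $M=T^{n+1}$ and let $h\in H_n(M;\mathbb Z)\cong\mathbb Z^{n+1}$ be primitive. On a torus, two degree one classes with zero cup product are proportional. So every $[S_i]$ is a multiple of $h$, and at least one is nonzero. A connected oriented hypersurface with nonzero class does not separate, so it meets some loop exactly once and its class is primitive. Hence $[S_i]=\pm h$ for some $i$.

Comparison with a linear subtorus gives $\Area(S_i)\le C|h|$, with $C=C(g)$. Primitive vectors have positive density in $\mathbb Z^{n+1}$, so $\cN_0(L)\ge cL^{n+1}$ for some $c>0$ and all large $L$. Theorem \ref{thm:main}(3) transfers this growth rate to every $\cN_p$.
\end{proof}

\end{document}
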